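\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bG}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
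\newcommand{\cX}{\mathcal X}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\rR}{\mathrm R}
\newcommand{\rD}{\mathrm D}
\newcommand{\an}{^{\mathrm{an}}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cHom}{\mathcal H\!\mathit{om}}
\newcommand{\ind}{\mathop{\text{\textup{``colim''}}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{GAGA theorems for cohomologically proper higher stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove properness from the GAGA theorems of Porta and Yu for higher algebraic stacks, in complex geometry and in non-archimedean geometry of characteristic zero.
We prove that a derived pushforward functor commutes with the analytification of coherent sheaves if and only if it preserves coherence.
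In the non-archimedean case, the same condition is necessary and sufficient for the categories of algebraic and analytic coherent sheaves to be equivalent.
In the complex case, it is necessary and sufficient for full faithfulness, and we describe the essential image by a test on curves.
We assume neither separatedness nor any condition on stabilizers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Serre's GAGA theorems \cite{Serre}, a projective variety and its analytification have the same coherent sheaves, with the same cohomology.
Porta and Yu \cite{PY} extended these theorems to proper morphisms of higher algebraic stacks.
For a stack, however, properness is a severe restriction.
It includes separatedness, which fails as soon as one point has an affine stabilizer of positive dimension.
So it excludes $\mathrm B\bG_m$ and the stack of semistable vector bundles on a curve.

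Coherent sheaves on these stacks nevertheless have finite dimensional cohomology groups.
In this paper, we show that this finiteness is the exact condition for algebraic and analytic cohomology to agree.
We then determine which analytic coherent sheaves are algebraic.

Let us first fix the setting.
The ground field $K$ is either $\C$, or a complete non-archimedean field of characteristic zero with non-trivial valuation and arbitrary residue characteristic.
The ring $A$ is $\C$ in the first case and a strictly $K$-affinoid algebra in the second.
Higher stacks, their analytifications and the derived $\infty$-categories $\Coh(X)\supset\Coh^+(X)$ are those of \cite{PY}.

A morphism of stacks locally finitely presented over $A$ is \emph{of finite type} if it is quasi-compact together with all its iterated diagonals.
Such a morphism $X\to Y$ is \emph{cohomologically proper} if for every affine scheme $Y'$ smooth over $Y$ and every coherent sheaf $\cF$ on $X\times_YY'$, each $H^q(X\times_YY',\cF)$ is a finite $\cO(Y')$-module.
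Proper morphisms have this property \cite[Theorem 1.1]{PY}.
So do stacks with a proper good moduli space \cite{Alper}, and quotients of proper schemes by arbitrary linear algebraic groups.

In Section \ref{sec:dev}, we set up an induction which reduces our problems to a stack with a dense rational section.
In Sections \ref{sec:descent} and \ref{sec:log}, we compute its cohomology with poles by logarithmic de Rham complexes, and prove a Nakayama lemma which rules out essential singularities.
This gives our first theorem in Section \ref{sec:GAGA1}.

\begin{thm}[GAGA-1, Theorems \ref{thm:comparison}, \ref{thm:converse}]\label{thm:A}
Let $f\colon X\to Y$ be a morphism of finite type between higher algebraic stacks locally finitely presented over $\Spec A$.
The following are equivalent:
\begin{enumerate}[(i)]
\item The morphism $f$ is cohomologically proper.
\item After any smooth base change on $Y$, the comparison morphism
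\[(\rR f_*\cF)\an\longrightarrow\rR f\an_*\cF\an\]
is an equivalence for every $\cF\in\Coh^+(X)$.
\end{enumerate}
\end{thm}

We study the existence theorem in Section \ref{sec:GAGA2}.
Here the two geometries differ.

\begin{thm}[Non-archimedean GAGA-2, Corollary \ref{cor:nonarch}]\label{thm:B}
Let $X$ be a higher algebraic stack of finite type over a $K$-affinoid algebra $A$.
The functor $\Coh(X)\to\Coh(X\an)$ is an equivalence if and only if $X$ is cohomologically proper over $A$.
\end{thm}

Over $\C$, the exponential defines a non-algebraic line bundle on the cohomologically proper stack $\mathrm B\bG_a$.
We call an analytic coherent sheaf $\cF$ \emph{moderate} if, whenever two algebraic curves in $X$ are identified away from a point, the induced isomorphism between the two pullbacks of $\cF$ is meromorphic at that point (Definition \ref{def:moderate}).

\begin{thm}[Complex GAGA-2, Proposition \ref{prop:ff}, Theorem \ref{thm:existence}]\label{thm:C}
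Let $X$ be a higher algebraic stack of finite type over $\C$.
The functor $\Coh(X)\to\Coh(X\an)$ is fully faithful if and only if $X$ is cohomologically proper.
In that case, its essential image consists of the complexes whose cohomology sheaves are moderate.
\end{thm}

\begin{rem}
The theorems of \cite{PY} also cover non-archimedean fields of positive characteristic.
Our proofs use characteristic zero in an essential way, and we do not know whether Theorems \ref{thm:A} and \ref{thm:B} hold without it.
\end{rem}

\medskip
\paragraph{\textbf{Related works}}
GAGA theorems for proper schemes are proved in \cite{SGA1,Kopf}.
The results of \cite{PY} have been extended to derived geometry and to more general bases, see \cite{HP,Wang}.
For quotients of complex varieties by reductive groups, Neeman \cite{Neeman} compared algebraic and analytic invariants, and Greb \cite{Greb} proved an equivariant Chow theorem when the good quotient is projective.

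Cohomological properness was introduced by Halpern-Leistner and Preygel \cite{HLP}.
Kubrak and Prikhodko \cite{KP} studied it for higher stacks and gave many examples.
For formal GAGA on non-separated stacks, see \cite{GZB,HLP,AHL}.

Our local computations follow the comparison theorems for de Rham cohomology \cite{Gro,Kiehl,Deligne}.
The variables $u_i$ in Lemma \ref{lem:local} come from \cite{Steenbrink,KH}.
Proposition \ref{prop:descent}(ii) is modeled on an argument of Bhatt and de Jong \cite{BdJ}.
Moderate sheaves are an analog of Deligne's regular connections \cite{Deligne}, and the estimate behind Theorem \ref{thm:B} goes back to Dwork and Robba \cite{DR}.

\section{Dévissage}\label{sec:dev}

\subsection{Notations}

An \emph{atlas} of a stack of finite type is a smooth surjection $u$ from an affine scheme.
Every quasi-coherent sheaf $\cG$ on such a stack is the union of the coherent subsheaves $\cG\cap u_*\cH$, for $\cH\subset u^*\cG$ coherent.
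Functors on sheaves are underived unless marked with $\rR$.
Sheaves on an analytic space live on its underlying topological space.
In the non-archimedean case, ``Stein'' means quasi-Stein.
We use GAGA for proper morphisms freely.

From now on, $Y$ is an affine scheme of finite type over $A$, and $X$ is a stack of finite type over $Y$.
For a quasi-projective $Y$-scheme $V$, we denote the projection by
\[p\colon X_V:=X\times_YV\longrightarrow V.\]
The comparison morphism of \cite{PY} lives on the lisse-étale site of $Y\an$.
So we fix a Stein space $T$ smooth over $Y\an$ (resp.\ an affinoid space $T$ quasi-smooth over $Y\an$).
Until the end of Section \ref{sec:comparison}, all analytifications are tacitly pulled back to $T$.
This preserves regularity and normal crossings divisors.

\begin{lem}\label{lem:inj}
Let $h\colon P\to U$ be a separated morphism of $Y$-schemes of finite type.
Let $\cN$ be coherent on $P$, and let $\cG\subset h_*\cN$ be coherent.
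Then $\cG\an\to h\an_*\cN\an$ is injective.
\end{lem}
\begin{proof}
Write $h=\pi\circ j$ with $j$ an open immersion and $\pi$ proper.
Choose a coherent extension $\cN'\subset j_*\cN$ with $\cG\subset\pi_*\cN'$.
No non-zero section of $\cN'$ is killed by the ideal of the complement of $P$.
By flatness the same holds for $(\cN')\an$, so $(\cN')\an\subset j\an_*\cN\an$.
We conclude by GAGA for $\pi$.
\end{proof}

\begin{lem}\label{lem:Beilinson}
Assume that $H^q(X,\cF)$ is a finite $\cO(Y)$-module for all $q$ and all coherent $\cF$.
Then $\rR^qp_*\cG$ is coherent for every quasi-projective $V$ and every coherent $\cG$ on $X_V$.
If the assumption holds after localization at each closed point of $Y$, then $\rR^qp_*\cG$ has finitely generated stalks.
\end{lem}
\begin{proof}
Extending $\cG$, we can assume that $V=\mathbb P^n_Y$.
By the resolution of the diagonal \cite{Beilinson}, the complex $\rR p_*\cG$ is a finite extension of the complexes $\rR\Gamma(X_V,\cG(-i))\otimes_{\cO(Y)}\Omega^i_{V/Y}(i)[i]$.
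We conclude because $X_V\to X$ is projective.
\end{proof}

\subsection{Slices}

Let $V$ be projective over $Y$, and let $\Gamma\subset X_V$ be an integral closed substack.
The \emph{complexity} of $\Gamma$ is the pair $(\Xi,e)$, where $\Xi$ is the image of $\Gamma$ in $X$ and $e$ is the dimension of the generic fiber of $\Gamma\to\Xi$.
We order such pairs lexicographically, first by inclusion.
This order is well-founded, and every integral closed substack strictly contained in $\Gamma$ has smaller complexity.

Every coherent sheaf has a finite filtration whose graded pieces live on integral closed substacks of its support.
So a statement which is stable under extensions can be proved for all $V$ at once, by induction on the complexity.
In the inductive step, it is known for torsion sheaves on every stack with the same complexity as $\Gamma$.

\begin{defin}
A \emph{slice} of $\Gamma$ is a dominant morphism $\sigma\colon V^\circ\to\Gamma$ from an integral affine scheme of finite type, such that no smaller closed subset of $V^\circ$ dominates $\Gamma$.
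A \emph{model} of $\Gamma$ is a slice together with an open immersion of $V^\circ$ into an integral projective $V$-scheme $V'$.
We denote by $\Gamma'\subset X_{V'}$ the reduced closure of the image of $(\sigma,\mathrm{id})$, and by $\pi\colon\Gamma'\to\Gamma$ the projection.
We write $\sigma$ also for the section $V^\circ\to\Gamma'$ of $p$.
\end{defin}

Slices exist by noetherian induction on an atlas.
A model remains a model when we shrink $V^\circ$ or replace $V'$ by a projective alteration.

\begin{lem}\label{lem:slice}
The projective surjection $\pi$ is generically finite.
So $\Gamma'$ has the same complexity as $\Gamma$.
\end{lem}
\begin{proof}
Let $\eta\colon\Spec\kappa\to\Gamma$ be a geometric generic point.
The $\kappa$-points of $V^\circ$ whose image is equivalent to $\eta$ form a constructible set $E$, and the fiber of $\pi$ over $\eta$ is its closure.
Since $\sigma$ is a slice, every point of $E$ lies over the generic point of $V^\circ$.
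If $E$ were infinite, some $\varphi\in\cO(V^\circ)$ would take all but finitely many values of $\kappa$ on $E$, and among them a rational number.
Then $\varphi$ would be equal to this constant, a contradiction.
\end{proof}

\section{Descent for pairs}\label{sec:descent}

In this section, we study functions which are analytic along a stack $\cX$ and algebraic along the fibers of a morphism $P\to\cX$.
We fix a quasi-projective $Y$-scheme $V$.
Let $\Aff_V$ be the category of schemes affine and of finite type over $V$.
Structure morphisms of schemes to $V$ are denoted by $g$.

\begin{defin}
A \emph{coefficient system} $\fE$ consists of exact functors $\fE_U$, for $U\in\Aff_V$, from quasi-coherent sheaves on $U$ to a fixed Grothendieck abelian category, with functorial pullback maps $\fE_U(\cG)\to\fE_{U'}(h^*\cG)$ for $h\colon U'\to U$.
We require that $\fE_U$ commutes with filtered colimits, and that the Čech complex of every smooth surjection $h$ is a resolution of $\fE_U(\cG)$.
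\end{defin}

Let $\cA$ be the category of $\cO_{V\an}$-modules.
After enlarging the universe, $\Ind(\cA)$ is a Grothendieck abelian category, in which $\cA$ is closed under kernels, cokernels and extensions \cite[\S 8.6]{KS}.
We put
\[\fA_U(\cG):=\ind_{\cH\subset g_*\cG}\cH\an,\qquad \fB_U(\cG):=\ind_{\cH\subset\cG}g\an_*\cH\an,\]
where $\cH$ runs over the coherent subsheaves.
These are coefficient systems with values in $\Ind(\cA)$, by smooth descent and the acyclicity of coherent sheaves on Stein spaces.
The natural map $\fA\to\fB$ is injective by Lemma \ref{lem:inj}.
Therefore $\fQ:=\fB/\fA$ is a coefficient system as well.

A morphism of arrows of stacks $(P''\to U'')\to(P'\to U')$ is called a \emph{cover} if $U''\to U'$ and $P''\to P'\times_{U'}U''$ are smooth and surjective.
Covers are stable under composition and base change.

\begin{defin}
Let $\sigma\colon P\to\cX$ be a morphism of stacks of finite type over $V$, with $P$ an affine scheme.
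A \emph{presentation} of $\sigma$ is a semi-simplicial arrow $P_\bullet\to U_\bullet$ in $\Aff_V$, augmented over $\sigma$, such that each $(P_n\to U_n)$ covers the $n$-th matching object.
\end{defin}

Presentations are constructed level by level, by choosing atlases.
For quasi-coherent sheaves $\cG$ on $\cX$ and $\cN$ on $P$, we denote by $\fE(U_\bullet,\cG)$ and $\fE(P_\bullet/U_\bullet,\cN)$ the complexes with terms $\fE_{U_n}(\cG|_{U_n})$ and $\fE_{U_n}(\cN|_{P_n})$.
Here we omit the exact direct image along $P_n\to U_n$.
The complex $\fE(P_\bullet/U_\bullet,\Omega^k)$ has terms $\fE_{U_n}(\Omega^k_{P_n/P})$.

\begin{prop}\label{prop:descent}
\begin{enumerate}[(i)]
\item There is a first quadrant spectral sequence
\[E_2^{a,b}=H^a\fE(U_\bullet,\rR^b\sigma_*\cN)\Longrightarrow H^{a+b}\fE(P_\bullet/U_\bullet,\cN).\]
If $\cX\in\Aff_V$, then $\fE(P_\bullet/U_\bullet,\cN)$ is a resolution of $\fE_\cX(\sigma_*\cN)$.
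\item The complex $\fE(P_\bullet/U_\bullet,\Omega^k)$ is acyclic for $k>0$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Consider the site of arrows $P'\to U'$ in $\Aff_V$ equipped with a $V$-morphism $P'\to P$, with the covers above.
Put $F(P'\to U'):=\fE_{U'}(\cN|_{P'})$, regarded in the derived $\infty$-category.
Every cover is the composition of one with $U''=U'$ and one with $P''=P'\times_{U'}U''$.
The functor $F$ satisfies descent for the first kind by exactness, and for the second kind by definition.
Both kinds are stable under base change, so $F$ is a sheaf \cite[Lemma 3.1.2]{LZ}.
It is hypercomplete because it is bounded below.

An arrow of stacks defines a sheaf on this site, so we can evaluate $F$ on it.
The value is computed by any semi-simplicial hypercovering \cite[\S A.5]{SAG}, in particular by a presentation.
This gives the second assertion.
The arrows $P\times_\cX U_a\to U_a$ form another hypercovering of $\sigma$.
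Using a smooth hypercovering of $P\times_\cX U_a$ with $U_a$ kept fixed, we find
\[H^bF(P\times_\cX U_a\to U_a)=\fE_{U_a}(\rR^b\sigma_*\cN|_{U_a}).\]
This gives the spectral sequence.

(ii) The scheme $P_j$ is affine and smooth over its matching object $M_j$.
So we can choose a complement $\cN_j$ to the pullback of $\Omega^1_{M_j/P}$ in $\Omega^1_{P_j/P}$.
Attaching the faces of the $n$-simplex one at a time, we obtain a decomposition
\[\Omega^1_{P_n/P}=\bigoplus_{\emptyset\ne\beta\subset[n]}\beta^*\cN_{|\beta|-1}\]
which is compatible with face maps.
The sheaves $\Omega^k_{P_n/P}$ have a decomposition of the same form, obtained by grouping terms according to the union of the faces involved.

We filter our complex by $j=\max\beta$.
This filtration is finite in each degree.
The $i$-th coface map fixes $\beta$ if $i>j$, and increases $j$ otherwise.
So the associated graded complex is a direct sum over $\beta$.
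Up to shift and sign, each summand is the augmented complex of the presentation $P_{j+1+\bullet}\to U_{j+1+\bullet}$ of $P_j\to U_j$, with coefficients pulled back from $P_j$.
It is acyclic by (i).
\end{proof}

\begin{cor}\label{cor:lowest}
Assume that $P$ is integral, and let $\Gamma\subset\cX$ be the reduced closure of its image.
Assume that $\fE(U_\bullet,\cG)$ is acyclic for torsion coherent sheaves $\cG$ on $\Gamma$, and that $\fE(P_\bullet/U_\bullet,\cO)\in\rD^{\ge N}$.
Then $\fE(U_\bullet,\cG)\in\rD^{\ge N}$ for every coherent sheaf $\cG$ on $\Gamma$.
\end{cor}
\begin{proof}
Otherwise, let $i<N$ be minimal such that $E^i:=H^i\fE(U_\bullet,-)$ is non-zero on some coherent sheaf $\cG$ on $\Gamma$.
Then $E^i$ is left exact on quasi-coherent sheaves on $\Gamma$, and the spectral sequence gives $E^i(\sigma_*\cO)=0$.
A generically injective map $\sigma^*\cG\to\cO_P^r$ induces a map $\cG\to(\sigma_*\cO)^r$ with torsion kernel.
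So $E^i(\cG)=0$, a contradiction.
\end{proof}

\section{Logarithmic de Rham complexes}\label{sec:log}

In this section, we compute $\fQ(P_\bullet/U_\bullet,\cO)$ by logarithmic de Rham complexes and prove a vanishing criterion for them.

\subsection{Polystable pairs}

Let $V$ be a regular quasi-projective $Y$-scheme, and let $Z\subset V$ be a strict normal crossings divisor.
Its components have local equations $t_1,\dots,t_m$, which define a morphism to $\bA^m$.

\begin{defin}
Let $W$ be a separated $V$-scheme of finite type, and let $D\subset W$ be a reduced closed subscheme.
The pair $(W,D)$ is \emph{polystable} over $(V,Z)$ if étale locally $W$ admits a smooth $V$-morphism to $V\times_{\bA^m}\Sigma$, where
\[\Sigma=\Big\{(t,x)\in\bA^m\times\bA^d\ \Big|\ \prod_{j\in J_l}x_j=t^{b_l}\text{ for all }l\Big\},\]
such that $D$ is the zero locus of $t_1\cdots t_mx_1\cdots x_d$.
Here the $J_l$ are disjoint non-empty subsets of $\{1,\dots,d\}$, and $b_l\in\mathbb N^m$.
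\end{defin}

Units can be absorbed into the $x_j$.
So near a given point, we can assume that all the $t_i$ and $x_j$ vanish at that point.
For the same reason, polystable pairs are stable under base changes $(V',Z')\to(V,Z)$ sending $V'\setminus Z'$ into $V\setminus Z$, provided we add the preimage of $Z'$ to the boundary.

The scheme $\Sigma$ is a normal toric variety, flat over $\bA^m$ with reduced fibers.
We denote by $M$ its character lattice, by $\chi^e$ the monomial with exponent $e\in M$, and by $L=\Z^m\subset M$ the lattice of monomials in $t$.
The quotient $M/L$ is free.

We use semistable reduction in the following form.
It is due to Adiprasito, Liu and Temkin, building on \cite{AK,ATW}.

\begin{thm}[{\cite[\S 4]{ALT}}]\label{thm:ALT}
Let $W\to V$ be a separated dominant morphism of finite type between integral excellent schemes of characteristic zero, and let $D\subsetneq W$ be closed.
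Assume that over a dense open subset of $V$, the scheme $W$ is smooth and $D$ is a relative normal crossings divisor.
Then there exist a regular projective alteration $V'\to V$, a polystable pair $(W',D')$ over some $(V',Z')$, and a projective morphism $W'\to W\times_VV'$ which is an isomorphism of pairs over $V'\setminus Z'$.
\end{thm}

In loc.\ cit.\ one obtains a semistable pair over a stack-theoretic modification of $V$.
We have pulled it back to an alteration.

\begin{prop}\label{prop:models}
Let $V^\circ$ be a dense affine open subset of an integral quasi-projective $Y$-scheme $V$.
Let $P_\bullet\to U_\bullet$ be a presentation of a section $\sigma\colon V^\circ\to X_V$, and let $N\ge1$.
After replacing $V$ by a projective alteration and shrinking $V^\circ$, the following holds.
The scheme $V$ is regular, $Z:=V\setminus V^\circ$ is a strict normal crossings divisor, and there are factorizations $P_n\subset W_n\to U_n$ for $n\le N$, compatible with face maps, such that $W_n\to U_n$ is proper and $(W_n,D_n:=W_n\setminus P_n)$ is polystable.
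\end{prop}
\begin{proof}
Suppose that $W_0,\dots,W_{n-1}$ are constructed.
Compactify $P_n$ over $U_n$.
After taking closures of graphs, the face maps extend to morphisms to $W_{n-1}$.
After resolution of singularities, the compactification is regular and its boundary has normal crossings.
Each of its components dominates $V$, because $P_n$ is smooth over $V^\circ$.
By generic smoothness, we can apply Theorem \ref{thm:ALT} to each component in turn, pulling back everything constructed before.
The semi-simplicial identities hold because $P_n$ is dense in $W_n$.
Finally we shrink $V^\circ$ to an affine open subset and resolve its complement.
\end{proof}

\subsection{Local computations}

Let $(W,D)$ be polystable over $(V,Z)$, and let $j\colon P=W\setminus D\to W$.
We write $\Omega^\bullet$ for the analytification of $\Omega^\bullet_{W/V}(\log D)$.

Every point $z\in V\an$ has an open neighborhood $S\times\Delta^m$ with $z\in S\times0$, where $\Delta^m$ is an open polydisc whose coordinates $t_i$ are the equations of the components of $Z$ through $z$.
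In the non-archimedean case, this is \cite[Theorem 1.18]{Kiehl}.
Let $\bar W\subset W\an$ be the fiber over $S\times0$, and let $\bar\Omega^\bullet:=\Omega^\bullet\otimes\cO_{\bar W}$.
For $I\subset\{1,\dots,m\}$ and a sheaf on a space over $\bA^m$, we write $j_{I*}$ for the direct image of its restriction to $\{\prod_{i\in I}t_i\neq0\}$.

\begin{lem}\label{lem:local}
\begin{enumerate}[(i)]
\item The map $\Omega^\bullet(r\,g^{-1}Z)\to\Omega^\bullet(rD)$ is a quasi-isomorphism for all $r\ge0$.
\item Over $V\setminus Z$, the map $\Omega^\bullet\to\rR j\an_*\Omega^\bullet_{P\an/V\an}$ is a quasi-isomorphism.
\item There is a zigzag of $K[t]$-linear quasi-isomorphisms, functorial in $I$ and in $(W,D)$,
\[(j_{I*}\Omega^\bullet)|_{\bar W}\ \simeq\ \big(j_{I*}(\bar\Omega^\bullet\boxtimes\cO_{\bA^m})\big)|_{\bar W\times0}.\]
\end{enumerate}
\end{lem}
\begin{proof}
We first construct the zigzag. Put
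\[C_I:=\big(j_{I*}(\Omega^\bullet_{W\an/S}(\log D)\boxtimes\cO_{\bA^m})\big)|_{\bar W\times0}\,[u_1,\dots,u_m],\qquad du_i=\dlog t_i.\]
Here $\dlog t_i$ is a form on $W\an$, while $j_I$ and the action of $K[t]$ refer to the factor $\bA^m$.
The differential is $\cO_{\bA^m}$-linear.
Set $u_i=0$ and $\dlog t_i=0$, and restrict either to the graph of $t\colon W\an\to\bA^m$ or to $\bar W\times\bA^m$.
This gives maps from $C_I$ to the two complexes in (iii).

All the assertions can be checked on the stalk at a point $w\in\bar W$.
Using the trace, we can pass to an étale neighborhood of $w$.
So we have a smooth morphism to $S\times\Sigma$ sending $w$ into $S\times0$.
Let $S'$ be the preimage of $S\times0$.
The germs of $W\an$ and $S'\times\Sigma$ at $w$ are étale over the same affine space over $S\times\Sigma$, and they agree over $S\times 0$.
Hence they are isomorphic (see \cite[Theorem 3.4.1]{Berkovich} in the non-archimedean case).

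A germ of a section of any of our complexes is now represented by a Laurent series $\sum_{e\in M}\omega_e\chi^e$, convergent for $0<|t_i|,|x_j|<\epsilon$ with some $\epsilon$.
The conditions on poles only restrict the set of exponents, and passing to $\bar W$ discards the multiples of the $t_i$.
The absolute value of $1/n$ in $K$ grows at most polynomially in $n$.
So we can divide the $\omega_e$ by non-zero integers of size $O(|e|)$ without losing convergence.

An element $\xi\in\operatorname{Hom}(M,\Z)$ is a logarithmic vector field, with $\xi\chi^e=\xi(e)\chi^e$.
For $e\notin L$, let $\xi$ be the first element of a fixed basis of $\operatorname{Hom}(M/L,\Z)$ with $\xi(e)\ne0$.
By Cartan's formula, the contraction $\iota_\xi/\xi(e)$ is a null-homotopy on the terms with exponent $e$.
So each complex relative to $V$ retracts onto its part with exponents in $L$.
In (i), both conditions on poles say for $e\in L$ that all $e_i\ge-r$, because the fibers of $\Sigma\to\bA^m$ are reduced.
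In (ii), we have $L=0$.
This proves (i) and (ii).
Since $\Sigma\to\bA^m$ is open at the origin, both complexes in (iii) retract onto the stalk of
\begin{equation}\label{eq:retract}
\big(\Omega^\bullet_{S'/S}\otimes\Lambda^\bullet(M/L)\big)\boxtimes j_{I*}\cO_{\bA^m}.
\end{equation}

On the terms of $C_I$ with exponent $e$, we have $d\iota_\xi+\iota_\xi d=\xi(e)+\sum_i\iota_\xi(\dlog t_i)\,\partial/\partial u_i$.
If $\xi(e)\ne0$, this operator is invertible, and in bounded degree in $u$ its inverse is a polynomial in $1/\xi(e)$.
Using a basis of $\operatorname{Hom}(M,\Z)$, we see that $C_I$ retracts onto its part with exponent $0$.
This part maps quasi-isomorphically onto \eqref{eq:retract}, by the Poincaré lemma for polynomials in $u$.
\end{proof}

\subsection{A Nakayama lemma}

We keep the data of Proposition \ref{prop:models}, and put $(W_{-1},D_{-1}):=(V,Z)$.
Let $B$ be the total complex of the $\rR g\an_*\Omega^\bullet_{W_n}$ for $-1\le n\le N$, with the $n$-th term shifted by $[-n]$.
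We compute it with Godement resolutions.
Let $\bar B$ be the complex on $S$ obtained in the same way from the $\bar\Omega^\bullet_{W_n}$.
We put $B(*Z):=\ind_rB(rZ)$.

\begin{lem}\label{lem:B}
We have $H^q(B(*Z))\simeq H^q\fQ(P_\bullet/U_\bullet,\cO)$ for $q<N$.
Moreover, the restriction of $B$ to $(V^\circ)\an$ lies in $\rD^{\ge N}$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:local}(i), $B(*Z)$ is quasi-isomorphic to the total complex of the $\ind_r\rR g\an_*\Omega^\bullet_{W_n}(rD_n)$.
The derived direct images of $\Omega^k_{W_n/V}(\log D_n)(rD_n)$ on $U_n$ are coherent.
Since $P_n$ is affine, their colimit is the direct image of $\Omega^k_{P_n/V}$, placed in degree zero.
Quasi-coherent sheaves are ind-objects of coherent sheaves, so GAGA for $W_n\to U_n$ gives
\[\ind_r\rR g\an_*\Omega^k_{W_n}(rD_n)\simeq\fB_{U_n}(\Omega^k_{P_n/V}).\]
By Proposition \ref{prop:descent}(ii), the rows $k>0$ do not contribute in degrees less than $N$.
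So in these degrees, $B(*Z)$ has the cohomology of the cone of $\ind_r\cO_V(rZ)\an\to\fB(P_\bullet/U_\bullet,\cO)$.
The source is quasi-isomorphic to $\fA(P_\bullet/U_\bullet,\cO)$, by descent along $P_\bullet\to V^\circ$.
This proves the first assertion.

Over $V^\circ$, Lemma \ref{lem:local}(ii) allows us to replace $W_n$ by $P_n$ in the definition of $B$.
So the second assertion is Proposition \ref{prop:descent} for the presentation $P_\bullet\to P_\bullet$ of the identity of $V^\circ$.
\end{proof}

We call $E\in\Ind(\cA)$ \emph{divisible} if, on every open set where a component of $Z$ has an equation $t$, the endomorphism $\bigoplus_rt^r$ of $\bigoplus_{r\ge1}E$ is invertible.
The direct sum is formed in $\cA$, on each term of the inductive system, so the condition is uniform in $r$.
This direct sum is an exact functor.
Hence divisible objects are closed under kernels, cokernels and extensions.
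An inductive system of sheaves on which the equations of $Z$ act invertibly is divisible.

\begin{prop}\label{prop:Nakayama}
Assume that $H^q\fQ(P_\bullet/U_\bullet,\cO)$ is divisible for $q<N$.
Then it vanishes for $q<N$.
Moreover, $\bar B\in\rD^{\ge N-m}$ on every $S$ as above.
\end{prop}
\begin{proof}
We work on $S\times\Delta^m$ with $m\ge1$.
Let $\mathrm{Kos}_r$ be the Koszul complex of $t_1^r,\dots,t_m^r$ over $K[t]$, in degrees $[-m,0]$.
The complex $\Omega^\bullet\otimes\mathrm{Kos}_r$ is acyclic outside $\bar W$.
So Lemma \ref{lem:local}(iii) with $I=\emptyset$ gives
\[(B\otimes\mathrm{Kos}_r)|_S\simeq\bar B\otimes_KK[t]/(t_1^r,\dots,t_m^r).\]
By Lemma \ref{lem:B} and divisibility, $\bigoplus_rB(*Z)\otimes\mathrm{Kos}_r$ lies in $\rD^{\ge N-m}$.
The transition maps of $B(*Z)$ are the multiplication by $\tau=t_1\cdots t_m$.
Hence for $q<N-m$, a single power $\tau^c$ kills $H^q(\bar B)\otimes K[t]/(t_1^r,\dots,t_m^r)$ for all $r$.
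Taking $r>c$, we obtain $\bar B\in\rD^{\ge N-m}$.

Next we compute the cohomology of $B$ with supports in $S$.
Let $S_1\subset S$ be a small Stein open subset.
Finite affine coverings of the $W_n$, compatible with face maps, give a Čech complex $C^\bullet$ of Fréchet spaces computing $\rR\Gamma(S_1,\bar B)$.
It is exact in degrees less than $N-m$.
Cohomology with supports in $\{t=0\}$ is computed by the Čech complex of the functors $j_{I*}$.
So Lemma \ref{lem:local}(iii) and Laurent expansion on $\bA^m$ give
\[\rR\Gamma(S_1,\rR\underline\Gamma_SB)\simeq C^\bullet\{t^{-1}\}[-m].\]
Here $E\{t^{-1}\}$ denotes the space of series $\sum_{b\in\Z_{>0}^m}v_bt^{-b}$ such that $R^{|b|}\nu(v_b)\to0$ for all $R$ and all continuous seminorms $\nu$ on $E$.

This construction preserves surjections $E\to E'$ of Fréchet spaces.
Indeed, let $\nu_k$ be increasing seminorms defining the topology of $E$, with quotient seminorms $\nu'_k$.
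Given a series $\sum v'_bt^{-b}$, choose $n_1<n_2<\cdots$ with $\nu'_k(v'_b)<k^{-|b|}$ for $|b|\ge n_k$.
For $n_k\le|b|<n_{k+1}$, lift $v'_b$ to $v_b$ with $\nu_k(v_b)<k^{-|b|}$.

It follows that $C^\bullet\{t^{-1}\}$ is exact in degrees less than $N-m$.
Thus $\rR\underline\Gamma_SB\in\rD^{\ge N}$ along every stratum of $Z$.
The same bound holds on the open stratum by Lemma \ref{lem:B}.
So $B\in\rD^{\ge N}$, and we conclude by Lemma \ref{lem:B} again.
\end{proof}

\section{Comparison of derived direct images}\label{sec:GAGA1}

In this section, we prove Theorem \ref{thm:A}.
Both of its conditions are tested on affine schemes smooth over the target, so we keep the notations of Section \ref{sec:dev}.

\subsection{The comparison theorem}\label{sec:comparison}

\begin{thm}\label{thm:comparison}
Assume that $X$ is cohomologically proper over $Y$.
For every quasi-projective $Y$-scheme $V$ and every $\cF\in\Coh^+(X_V)$, the cone $Q_V(\cF)$ of $(\rR p_*\cF)\an\to\rR p\an_*\cF\an$ is zero.
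\end{thm}
\begin{proof}
By truncation, extension of coherent sheaves and dévissage, we can assume that $V$ is projective, that $\cF$ is a sheaf on an integral $\Gamma\subset X_V$, and that the theorem holds in smaller complexity.
Suppose that it fails on $\Gamma$.
Let $i$ be minimal such that $H^iQ_V(\cF)\ne0$ for some coherent sheaf $\cF$ on $\Gamma$, and let $N>\max(i,0)$.
Choose a model $V'$ of $\Gamma$ and a presentation of $\sigma\colon V^\circ\to X_{V'}$ as in Proposition \ref{prop:models}.

For a coherent sheaf $\cG$ on $\Gamma'$, put $Q^a(\cG):=H^a\fQ(U_\bullet,\cG)$.
We have $H^a\fB(U_\bullet,\cG)=\rR^ap\an_*\cG\an$.
Since $\rR^ap_*\cG$ is coherent by Lemma \ref{lem:Beilinson}, the ind-object $H^a\fA(U_\bullet,\cG)$ is constant, equal to $(\rR^ap_*\cG)\an$.
Therefore $Q^a(\cG)$ belongs to $\cA$, and it vanishes if and only if $H^aQ_{V'}(\cG)$ does.

By Lemma \ref{lem:slice} and the induction hypothesis, the $Q^a$ vanish on torsion sheaves.
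So the map $\cG(-Z)\to\cG$ induces isomorphisms $Q^a(\cG)(-Z)\simeq Q^a(\cG)$.
In other words, the equations of $Z$ act invertibly on $Q^a(\cG)$.
Letting $\cG$ run over the coherent subsheaves of $\rR^b\sigma_*\cO$, we see that all terms of the spectral sequence of Proposition \ref{prop:descent}(i) for $\fQ$ are divisible.
Proposition \ref{prop:Nakayama} then gives $\fQ(P_\bullet/U_\bullet,\cO)\in\rD^{\ge N}$.
By Corollary \ref{cor:lowest}, $Q_{V'}(\cG)\in\rD^{\ge N}$ for all $\cG$.

The functor $H^iQ_V$ is left exact on coherent sheaves on $\Gamma$, and the kernel of $\cF\to\pi_*\pi^*\cF$ is torsion.
Writing $\pi$ also for $V'\to V$, the minimality of $i$ and GAGA for $\pi$ give
\[H^iQ_V(\cF)\hookrightarrow H^iQ_V(\pi_*\pi^*\cF)=H^iQ_V(\rR\pi_*\pi^*\cF)=H^i\big(\rR\pi\an_*Q_{V'}(\pi^*\cF)\big)=0.\]
This is a contradiction.
\end{proof}

\subsection{The converse}

Let $\cF$ be a coherent sheaf on $X$.
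The module $H^q(X,\cF)$ is computed by a Čech complex, so it has countably many generators $h_1,h_2,\dots$.

\begin{lem}\label{lem:Baire}
Let $T_1\supset T_2\supset\cdots$ be Stein open subsets (resp.\ affinoid domains) of $Y\an$.
Assume that every class in $H^q(X\an\times_{Y\an}T_1,\cF\an)$ becomes an $\cO(T_n)$-linear combination of $h_1,\dots,h_n$ over $T_n$, for some $n$.
Then one $n$ works for all classes.
\end{lem}
\begin{proof}
The Čech cocycles over $T_1$ form a Fréchet space.
Those for which a given $n$ works form the image of a continuous linear map from a Fréchet space.
By Baire's theorem one of these images is not meager.
By the open mapping theorem it is the whole space.
\end{proof}

\begin{thm}\label{thm:converse}
Assume that $(\rR f_*\cF)\an\to\rR f\an_*\cF\an$ is an equivalence for every coherent sheaf $\cF$ on $X$.
Then $f\colon X\to Y$ is cohomologically proper.
\end{thm}
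\begin{proof}
Apply Lemma \ref{lem:Baire} to a fundamental system of neighborhoods of a closed point $y\in Y$.
It shows that $H^q(X,\cF)\otimes\cO_{Y\an,y}$ is finitely generated.
By faithful flatness, so is $H^q(X,\cF)_y$.
By Lemma \ref{lem:Beilinson}, all the sheaves $\rR^qp_*\cG$ have finitely generated stalks.
We prove that they are coherent by induction on the complexity.
Given $\Gamma$ and $N$, choose $V'$, $\Gamma'$ and a presentation as in the previous proof.

Let $\cA'$ be the category of Zariski sheaves of $\cO_{V'}$-modules.
The formula $\fB'_U(\cG):=\ind_{\cH\subset\cG}g_*\cH$ defines a coefficient system with values in $\Ind(\cA')$.
Over $V^\circ$, Lemma \ref{lem:local}(i) also holds for the Zariski topology, by the residue argument of \cite[Lemma 2.10]{EV}.
So the proof of Lemma \ref{lem:B} shows that over $V^\circ$, the ind-object $H^q\fB'(P_\bullet/U_\bullet,\cO)$ is constant for $q<N$: it is the algebraic logarithmic de Rham cohomology of $W_\bullet$.
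It is therefore equal to its colimit, which is $\cO$ for $q=0$ and zero otherwise.

The modules which are coherent on some dense open subset form a Serre subcategory of $\cA'$.
We apply Corollary \ref{cor:lowest} to the image of $\fB'$ in the ind-objects of the quotient category.
We find that $\cM:=\rR^qp_*\cG$ is coherent outside an effective Cartier divisor $Z_1$, for $\cG$ coherent on $\Gamma'$ and $q<N$.
Let $\cJ$ be the ideal of $Z_1$.
The kernel and the cokernel of $\cG(-Z_1)\to\cG$ are torsion, so $\cM/\cJ\cM$ is coherent by induction.
Choose a coherent $\cM'\subset\cM$ which surjects onto $\cM/\cJ\cM$ and equals $\cM$ outside $Z_1$.
Nakayama's lemma on stalks gives $\cM'=\cM$.

Finally, suppose that some $\rR^ip_*\cF$ with $\cF$ on $\Gamma$ is not coherent.
Take $i$ minimal and $N>i$.
As in the previous proof, $\rR^ip_*\cF$ embeds modulo coherent sheaves into $H^i(\rR\pi_*\rR p_*\pi^*\cF)$.
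The latter is coherent, a contradiction.
\end{proof}

\section{The existence theorem}\label{sec:GAGA2}

In this section, we prove Theorems \ref{thm:B} and \ref{thm:C}.
We take $Y=\Spec A$.

\begin{prop}\label{prop:ff}
The functor $\Coh(X)\to\Coh(X\an)$ is fully faithful if and only if $X$ is cohomologically proper.
In that case, a complex lies in the essential image if and only if its cohomology sheaves do.
\end{prop}
\begin{proof}
Full faithfulness gives $H^q(X,\cF)\simeq H^q(X\an,\cF\an)$.
This module is finite by Lemma \ref{lem:Baire} with all $T_n=Y\an$, and we conclude by Lemma \ref{lem:Beilinson}.

Conversely, for coherent sheaves $\cF$ and $\cG$, the complex $\rR\cHom(\cF,\cG)$ lies in $\Coh^+(X)$ and commutes with analytification.
So Theorem \ref{thm:comparison} identifies the algebraic and analytic Ext groups.
The passage to unbounded complexes and the last assertion follow by the truncation arguments of \cite[Proposition 7.3, Corollary 7.5]{PY}, which make no further use of properness.
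\end{proof}

From now on, $X$ is cohomologically proper.
So is $X_V$ for $V$ projective.
In particular, algebraic sheaves on $X_V\an$ are closed under extensions.

\subsection{Subsheaves of algebraic sheaves}

\begin{lem}\label{lem:sections}
Every integral $\Gamma\subset X_V$ has a model such that $V'$ is regular, $Z=V'\setminus V^\circ$ is a divisor, and $V'$ is covered by finitely many open subsets $V_i\supset V^\circ$ on which $\sigma$ extends to sections $\sigma_i\colon V_i\to\Gamma'$.
\end{lem}
\begin{proof}
Take any model, and let $\kappa$ be an algebraic closure of its function field.
Let $(R,\mathfrak m)$ be a valuation ring of $\kappa$ over $A$.
We claim that the $\kappa$-point $\sigma$ of $\Gamma$ extends to $R$.
We can assume that $R\neq\kappa$.
Let $U$ be an atlas of $\Gamma$, and let $E\subset U\otimes_A\kappa$ be the constructible set of points equivalent to $\sigma$.

Suppose that the closure of $E$ in $U\otimes_AR$ has empty closed fiber.
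Then $\sum a_k\varphi_k=1$ on $E$, with $a_k\in\mathfrak m$ and $\varphi_k\in\cO(U)$.
After an alteration, the $a_k$ are functions near the center $v\in V'$ of $R$, vanishing at $v$.
Over a neighborhood of $v$, the relation holds on $\Gamma'\times_\Gamma U$, in which $E$ has dense image.
So the Koszul complex of the $a_k$ on $\rR p_*\cO_{\Gamma'}$ is acyclic near $v$.
By Lemma \ref{lem:Beilinson} and Nakayama's lemma, $\rR p_*\cO_{\Gamma'}$ vanishes near $v$.
This is absurd, since $\Gamma'$ dominates $V'$.

Therefore $E$ has a point with integral coordinates over some valued extension of $\kappa$.
By the model completeness of algebraically closed valued fields \cite{Robinson}, it has one over $\kappa$.
This proves the claim.
The extension is defined near the center of $R$ on some alteration of $V'$.
The Riemann--Zariski space of $\kappa$ over $A$ is quasi-compact, so finitely many such open subsets suffice.
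We conclude by passing to a common regular alteration and shrinking $V^\circ$.
\end{proof}

We use such models from now on.
The space $(V^\circ)\an$ is irreducible (see \cite{Conrad} in the non-archimedean case), and $\sigma(V^\circ)$ contains a dense open substack of $\Gamma$.
A coherent sheaf on $\Gamma\an$ is called \emph{torsion} if its support is not $\Gamma\an$.
Coherent sheaves on $\Gamma\an$ are locally free near a general point $\sigma(v)$.
So a map which is injective on the fiber at a general point has torsion kernel.

\begin{lem}\label{lem:compact}
\begin{enumerate}[(i)]
\item A decreasing sequence of closed analytic subsets of $\Gamma\an$ with empty intersection has an empty member.
\item Every torsion sheaf $\cN$ on $\Gamma\an$ is killed by a non-zero algebraic ideal.
\end{enumerate}
\end{lem}
\begin{proof}
Choose compact subsets of the $V_i\an$ which cover $(V')\an$.
Their images under the $\sigma_i$ cover the analytification of a dense open substack of $\Gamma$.
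So (i) follows by noetherian induction.

The union of $Z\an$ and the support of $\sigma^*\cN$ is a closed analytic subset of $(V')\an$, as we see by using the $\sigma_i^*\cN$.
It is algebraic by GAGA, and it is not everything.
Since $\sigma$ is a slice, the support of $\cN$ lies in the zero locus of a non-zero algebraic ideal $\cJ$.
We conclude by applying (i) to the supports of the $\cJ^k\cN$.
\end{proof}

\begin{prop}\label{prop:Chow}
Coherent subsheaves and quotients of algebraic sheaves on $X_V\an$ are algebraic.
\end{prop}
\begin{proof}
By Proposition \ref{prop:ff}, it suffices to treat a quotient $\cG\an\to\cN$.
We argue by induction on the complexity, with $\cG$ living on an integral $\Gamma$.
Choose a coherent extension $\cE$ of $\sigma^*\cG$ to $V'$, small enough to map to each $\sigma_i^*\cG$.
The images of $\cE\an$ in the sheaves $\sigma_i^*\cN/\text{torsion}$ glue to a quotient of $\cE\an$, which is algebraic by GAGA.
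So $\sigma^*\cN/\text{torsion}=\cN_0\an$ for a quotient $\cN_0$ of $\sigma^*\cG$.

Let $\cG'$ be the kernel of $\cG\to\sigma_*\cN_0$.
By Lemma \ref{lem:inj}, applied on atlases, $(\cG')\an$ is the kernel of $\cG\an\to\cN\to\sigma\an_*\cN_0\an$.
So $\cN$ is an extension of $(\cG/\cG')\an$ by the kernel $\cN'$ of $\cN\to\sigma\an_*\cN_0\an$.
The sheaf $\cN'$ is torsion, and it is a quotient of $(\cG')\an$.
It is algebraic by Lemma \ref{lem:compact}(ii) and the induction hypothesis.
\end{proof}

\subsection{Moderate sheaves}

\begin{defin}\label{def:moderate}
A \emph{test curve} consists of a regular one-dimensional scheme $C$ of finite type over $A$, a closed point $c$, morphisms $x,y\colon C\to X$, and an equivalence $\alpha\colon x\simeq y$ over $C\setminus c$.
A coherent sheaf $\cF$ on $X\an$ is \emph{moderate} if for every test curve, $\alpha$ sends germs of sections of $x^*\cF$ at $c$ to sections of $y^*\cF$ with at most a pole at $c$.
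\end{defin}

Algebraic sheaves are moderate.
Moderate sheaves are stable under pullbacks, quotients and tensor products.

\begin{lem}\label{lem:curves}
Let $D$ be a divisor in a regular scheme $W$ of finite type over $A$.
Let $x,y\colon W\to X$ be morphisms with an equivalence $\alpha$ over $W\setminus D$, and let $\cF$ be moderate.
Then there is $n$ such that $\langle\mu,\alpha s\rangle$ is a section of $\cO(nD)\an$, for all local sections $s$ of $x^*\cF$ and $\mu$ of $(y^*\cF)^\vee$.
\end{lem}
\begin{proof}
Fix a component of $D$.
Let $D'$ be the open subset of its analytification where $D$ is smooth and both pullbacks of $\cF$ are locally free modulo torsion.
It is dense and connected.
At a classical point of $D'$, choose algebraic local coordinates $(t,z)$ with $D=\{t=0\}$.
Let $\sum_ka_k(z)t^k$ be the matrix of $\alpha$ modulo torsion.
For every small $z_0$ with coordinates in $K$, the algebraic curve $\{z=z_0\}$ shows that $a_k(z_0)=0$ for $k\ll0$.
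By Baire's theorem, $a_k=0$ for all $k$ less than some $-n$.
The identity principle for Laurent coefficients gives the same bound along all of $D'$.
We conclude because analytic functions extend across subsets of codimension two (see \cite{Lut} in the non-archimedean case).
\end{proof}

\begin{thm}\label{thm:existence}
A coherent sheaf on $X\an$ is algebraic if and only if it is moderate.
\end{thm}
\begin{proof}
We prove that a moderate sheaf $\cF$ on $X_V\an$ is algebraic, by induction on the complexity.
Filtering by products of algebraic ideals gives moderate graded pieces.
So we can assume that $\cF$ lives on an integral $\Gamma$.

It suffices to find a map from $\cF$ to an algebraic sheaf with torsion kernel $\cN$.
Indeed, its image is algebraic by Proposition \ref{prop:Chow}.
By Lemma \ref{lem:compact} and the Artin--Rees lemma, $\cN$ embeds into $\cF/\cJ\cF$ for a non-zero algebraic ideal $\cJ$.
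So $\cN$ is algebraic by the induction hypothesis and Proposition \ref{prop:Chow}.

Put $\cF':=\pi^*\cF$, $\cL:=(\sigma^*\cF')^\vee$ and $\cL_i:=(\sigma_i^*\cF')^\vee$.
Let $j\colon V^\circ\to V'$ be the inclusion.
For a coherent subsheaf $\cG\subset\sigma_*\cO$ on $\Gamma'$, Lemma \ref{lem:inj} gives an inclusion
\[\cH:=p\an_*\cHom(\cF',\cG\an)\ \subset\ p\an_*\cHom(\cF',\sigma\an_*\cO)=j\an_*\cL.\]

We claim that $\cL_i\subset\cH$ on each $V_i\an$ when $\cG$ is large.
Let $U$ be an atlas of $\Gamma'$, and let $P$ be an atlas of $U\times_{\Gamma'}V^\circ$.
Write $P=W\setminus D$, with $W$ regular, $D$ a divisor and $\rho\colon W\to U$ projective.
Over $V_i$, the morphisms $W\to U\to\Gamma'$ and $\sigma_i\circ g$ are equivalent on $P$.
By Lemma \ref{lem:curves}, there is $n$ such that every local section of $\cL_i$ maps $\cF'|_U$ into $(\rho_*\cO(nD))\an$.
The sheaf $\sigma_*\cO|_U$ consists of the functions on $P$ which descend to $U\times_{\Gamma'}V^\circ$.
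We apply Lemma \ref{lem:inj} to the image of $\rho_*\cO(nD)$ under the Čech differential.
It shows that our maps take values in the analytification of the coherent sheaf $\rho_*\cO(nD)\cap\sigma_*\cO|_U$.
Any $\cG$ whose restriction to $U$ contains this sheaf satisfies the claim.

We fix such a $\cG$.
The counit $\sigma^*\cG\to\cO$ extends to maps $\sigma_i^*\cG\to\cO(rZ)$ for some $r$.
So on $V_i\an$ we have $\cH\subset\cL_i(rZ)\subset\cH(rZ)$, and therefore
\[\cH=\ker\Big(\cL_i(rZ)\longrightarrow p\an_*\cHom\big(\cF',(\cG(rZ)/\cG)\an\big)\Big).\]
The target depends only on the restriction of $\cF'$ to $p^{-1}(rZ)$, which is algebraic by the induction hypothesis.
So the target is coherent by Theorem \ref{thm:comparison}.
Hence $\cH$ is coherent.

By GAGA on $V'$, there is a surjection $\cE\an\to\cH$ with $\cE$ a vector bundle.
It defines a map $\cF\to\big(\pi_*(\cG\otimes p^*\cE^\vee)\big)\an$.
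Since $\cH=\cL$ over $V^\circ$, this map is injective on the fiber at a general point $\sigma(v)$.
So its kernel is torsion.
\end{proof}

Together with Proposition \ref{prop:ff}, this proves Theorem \ref{thm:C}.

\subsection{The non-archimedean case}

The following lemma has no archimedean analog.

\begin{lem}[cf.\ \cite{DR}]\label{lem:DR}
Let $E$ be a non-archimedean valued field with valuation ring $E^\circ$.
Let $\xi_1,\dots,\xi_d$ be commuting derivations of $E$ with $|\xi_ka|\le|a|$ for all $a$, and let $s\in E^r$.
Then every derivative $\xi^bs$, for $b\in\mathbb N^d$, is an $E^\circ$-linear combination of those with all $b_k<r$.
\end{lem}
\begin{proof}
Every $a\ne0$ is killed by the operator $\xi_k-(\xi_ka)/a$, whose coefficients lie in $E^\circ$.
Given a vector in $E^r$, we compose $r$ such operators to kill its coordinates one after another.
So the vector is killed by a monic operator of order $r$ in $\xi_k$ with coefficients in $E^\circ$.
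Applying this to the $\xi^bs$ with $b_k=0$, we see that the $E^\circ$-module in question is stable under $\xi_k$.
\end{proof}

\begin{prop}\label{prop:automatic}
If $K$ is non-archimedean, every coherent sheaf $\cF$ on $X\an$ is moderate.
\end{prop}
\begin{proof}
Let $(C,c,x,y,\alpha)$ be a test curve.
We are free to replace $(C,c)$ by a neighborhood of $c$ or by a ramified covering.
Let $\sigma\colon C\setminus c\to X_C$ be given by $x$, and choose a presentation $P_\bullet\to U_\bullet$.
We can assume that $x$ and $y$ lift to $U_0$, and that over $C\setminus c$ these lifts, with their equivalences to $\sigma$, lift to $P_0$.
We apply Proposition \ref{prop:models} with $N=2$, and shrink $C$ so that $Z=\{c\}$.
By properness, the two lifts extend to sections $\gamma_x,\gamma_y$ of $W:=W_0$.

\emph{Step 1: connectedness.}
By Theorem \ref{thm:comparison} and Proposition \ref{prop:descent}(i), the complex $\fQ(P_\bullet/U_\bullet,\cO)$ is acyclic.
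So Proposition \ref{prop:Nakayama} gives $H^0(\bar B)=0$.
This means that a function on the fiber $\bar W_0$ over $c$, with zero differential and equal pullbacks to $\bar W_1$, belongs to the residue field of $c$.
Therefore the coequalizer of $\pi_0(\bar W_1)\rightrightarrows\pi_0(\bar W_0)$, formed with geometric connected components, is a point.

\emph{Step 2: the connection.}
Let $\cF_W$ be the pullback of $\cF$ along $h\colon W\to U_0\to X$.
On $P_0\an$ it is identified with $g^*\sigma^*\cF$, so it has a connection $\nabla$ relative to $C$.
We claim that $\nabla$ has only poles along $D_0$.

Work étale locally on $W$, with an equation $\varphi$ of $D_0$ and a relative algebraic vector field $\xi\colon W[\varepsilon]\to W$.
The morphisms $h\circ\xi$ and $h\circ\mathrm{pr}$ are equivalent over $P_0[\varepsilon]$, by an equivalence which is the identity modulo $\varepsilon$.
Let $R$ be an atlas of $W\times_XW$.
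Lift the diagonal of $W$ to $R$, and then lift the equivalence by smoothness.
This gives a derivation $\cO(R)\to\cO(W)[1/\varphi]$.
After multiplication by some $\varphi^n$, it takes values in $\cO(W)$.
So the equivalence attached to $\varphi^n\xi$ extends to $W[\varepsilon]$.
Hence $\varphi^n\nabla_\xi$ acts on $\cF_W$, proving the claim.

\emph{Step 3: meromorphic horizontal sections.}
We now extend the ground field to a completed algebraic closure.
We replace $C\an$ by a small disc with coordinate $t$, such that $\sigma^*\cF\simeq\cO^r$ on the punctured disc.
Let $w$ be a classical point of $\bar W_0$.
We claim that $\sigma^*\cF$ has $r$ generically independent sections on a punctured disc, whose pullbacks are meromorphic sections of $\cF_W$ near $w$.

Adding coordinates, we identify a neighborhood of $w$ with a neighborhood of the origin in some $\Sigma$ over $\bA^1$.
Let $\varphi$ be the product of all the coordinates, and let $\xi_1,\dots,\xi_d$ be a basis of $\operatorname{Hom}(M/L,\Z)$.
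A section $s$ of $\cF_W$ near $w$ is a vector of $r$ Laurent series, on which $\nabla_{\xi_k}$ acts as $\xi_k$.
Let $\mu$ be a section of $\cF_W^\vee$ near $w$.
By Step 2, there is $n$ such that $\varphi^n\langle\mu,\xi^bs\rangle$ is holomorphic at $w$ whenever all $b_k<r$.

For every Gauss norm on Laurent series we have $|\xi_ka|\le|a|$, and the same holds on the fraction field.
So Lemma \ref{lem:DR} shows that for \emph{every} $b$, the function $\varphi^n\langle\mu,\xi^bs\rangle$ has bounded Gauss norms near the origin.
It is therefore holomorphic.

Write $s=\sum_{e\in M/L}s_e$ according to the classes of the exponents.
Let $\lambda$ vary in the affinoid torus with character lattice $M/L$, which acts on our neighborhood.
Consider the analytic function
\[\varphi^n\sum_{e\in M/L}\lambda^e\langle\mu,s_e\rangle.\]
The coefficient of any monomial which is not regular on $\Sigma$ is an analytic function of $\lambda$.
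We have just shown that all its derivatives vanish at $\lambda=1$.
So it vanishes identically, and each $\langle\mu,s_e\rangle$ is meromorphic.
Now $s_e$ is a monomial times a vector of Laurent series in $t$, that is, times a section of $\sigma^*\cF$.
The pullback of this section is a meromorphic section of $\cF_W^{\vee\vee}$, hence of $\cF_W$, since the two sheaves agree on $P_0\an$.
As $s$ and $e$ vary, these sections span $\sigma^*\cF$ generically.
This proves the claim.

\emph{Step 4: conclusion.}
Let $\gamma$ be a germ of an analytic section of $W$ which maps the punctured disc to $P_0\an$.
Let $\cM_\gamma$ be the space of germs of sections of $\sigma^*\cF$ on the punctured disc which are meromorphic as sections of $\gamma^*\cF$.
It has dimension $r$ over the field of meromorphic germs.
The $r$ sections of Step 3 form a basis of $\cM_\gamma$ whenever $\gamma(c)$ is near $w$.
By the identity principle, as in Lemma \ref{lem:curves}, they remain meromorphic along a dense Zariski open subset of each irreducible component of $\bar W_0$ through $w$.
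Therefore $\cM_\gamma$ depends only on the connected component of $\bar W_0$ containing $\gamma(c)$.

Every connected component of $\bar W_1$ meets such a section of $W_1$.
Its two faces define equivalent morphisms to $X$, compatibly with the equivalences to $\sigma$.
So they give the same space $\cM_\gamma$.
By Step 1, all the $\cM_\gamma$ coincide.
The equality $\cM_{\gamma_x}=\cM_{\gamma_y}$ says that $\alpha$ is meromorphic, completing the proof.
\end{proof}

\begin{cor}\label{cor:nonarch}
If $K$ is non-archimedean, the functor $\Coh(X)\to\Coh(X\an)$ is an equivalence for every cohomologically proper $X$, and for no other $X$ of finite type.
\end{cor}
\begin{proof}
Combine Proposition \ref{prop:ff}, Theorem \ref{thm:existence} and Proposition \ref{prop:automatic}.
\end{proof}

\subsection{The complex case}

If $X$ is proper, the equivalence $\alpha$ of a test curve extends over $c$ after a ramified covering.
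So every coherent sheaf is moderate, and we recover \cite[Theorem 1.3]{PY} over $\C$.
We can also replace separatedness by the S-completeness of \cite{AHH}.

\begin{cor}
Let $X$ be a cohomologically proper and S-complete algebraic $1$-stack over $\C$, for example a stack of finite type with affine diagonal and a proper good moduli space.
Then $\Coh(X)\simeq\Coh(X\an)$.
\end{cor}
\begin{proof}
Take a test curve, with uniformizer $t$ at $c$, and put $\Sigma=\{ab=t\}\subset C\times\bA^2$.
After shrinking $C$, S-completeness gives a morphism $[\Sigma/\bG_m]\to X$ which restricts to $x$ and $y$ on $\{a\ne0\}$ and $\{b\ne0\}$, glued by $\alpha$.
The pullback of $\cF$ to $\Sigma\an$ is $\C^*$-equivariant.
By Fourier expansion, it is generated near the origin by eigenvectors.
Their restrictions to the curves $\{a=\epsilon\}$ and $\{b=\epsilon\}$ generate $x^*\cF$ and $y^*\cF$ at $c$, and $\alpha$ matches them up to constants and powers of $t$.
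So $\cF$ is moderate.
\end{proof}

\begin{rem}
Over $\C$, essential surjectivity cannot be read off from $\Coh(X)$.
Let $G$ be the universal vector extension of an elliptic curve.
We have $\rR\Gamma(G,\cO)=\C$ by \cite{Laumon}, so $\mathrm BG$ has the same coherent sheaves and the same cohomology as a point.
But $G\an\simeq(\C^*)^2$ has non-trivial characters.
\end{rem}

\end{document}
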